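\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\P{\mathbb{P}}
\def\Mc{\mathcal{M}}
\def\Oc{\mathcal{O}}
\def\Vc{\mathcal{V}}
\def\mf{\mathfrak{m}}
\def\eps{\varepsilon}
\def\ol{\overline}
\def\ge{\geqslant}
\def\le{\leqslant}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Irreducibility of Preperiodic Curves]
{Irreducibility of Preperiodic Curves of Quadratic Rational Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Quadratic rational maps with a critical point of preperiod $k\ge 2$ and period $n\ge 1$ form an algebraic curve in the moduli space.
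We prove that all these curves are irreducible, as conjectured by Buff, Epstein and Koch.
The proof combines the Hodge index theorem, dynamics over Puiseux series, and reduction modulo $2$.
As an application, we represent a large class of post-critically finite maps as captures of a polynomial chosen in advance.
\end{abstract}

\maketitle

\section{Introduction}
A quadratic rational map has two critical points.
If both have finite orbits, then the map is \emph{post-critically finite} and is determined by combinatorial data.
Shepelevtseva and Timorin \cite{ST} encode such data by invariant spanning trees.
Their main examples, matings and captures, are built from polynomials.
There is a geometric reason to start with polynomials.
Keep the combinatorics of one critical orbit and release the other critical point.
The map then moves along an algebraic curve, and this curve passes through polynomials.
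A basic question about any classification organized in this way is whether the curve is in one piece.
Questions of this kind go back to Milnor \cite{M93}.
We give the answer for all strictly preperiodic critical orbits.

We write $\Mc_2$ for the space of quadratic rational maps up to M\"obius conjugacy, and $f^j$ for the $j$-th iterate of $f$.

\begin{dfn}[Preperiodic curve]
A point $x$ has \emph{type} $(k,n)$ if $k$ is the least integer for which $f^k(x)$ is periodic, and $n$ is the exact period of $f^k(x)$.
The curve $\Vc_{k,n}\subset\Mc_2$ is the Zariski closure of the set of maps with a critical point of type $(k,n)$.
\end{dfn}

A critical value of a quadratic map has only one preimage, so $k=1$ does not occur.
Buff, Epstein and Koch \cite{BEK} conjectured that the curves $\Vc_{k,n}$ are irreducible, and proved this for $n=1$.
We prove their conjecture for every $k\ge 2$.
The periodic case $k=0$ is not considered in this paper.

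\begin{thmA}
The curve $\Vc_{k,n}$ is irreducible over $\C$ for all $k\ge 2$ and $n\ge 1$.
\end{thmA}

In other words, any two maps with critical points of the same type $(k,n)$ can be deformed into each other without changing this type.

Theorem A has a consequence for captures, see \cite{Rees} and \cite[Section 2.3]{ST}.
Let $p$ be a post-critically finite quadratic polynomial, and let $\beta$ be a path from $\infty$ to a strictly preperiodic point of $p$.
Assume that $\beta$ avoids the forward images of its endpoint and of the finite critical point.
Let $\sigma_\beta$ be the result of an isotopy that drags $\infty$ along $\beta$ and does not move these forward images.
The branched covering $\sigma_\beta\circ p$ is called a \emph{capture} of $p$.
The Polynomial-and-Path Theorem of Rees \cite[Section 1.8]{Rees} represents certain hyperbolic maps as captures of \emph{some} polynomial.
In the preperiodic setting, we can use \emph{any} polynomial of the right type.

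\begin{thmB}
Let $R$ be a post-critically finite quadratic rational map with a critical point $c_1$ of type $(k,n)$, where $k\ge 2$.
Suppose that the other critical point is not periodic, does not belong to the orbit of $c_1$, and is never mapped to a fixed point.
Let $p$ be any quadratic polynomial whose finite critical point has type $(k,n)$.
Then $R$ is Thurston equivalent to a capture of $p$.
\end{thmB}

\subsection{The linking divisor}
The main idea is to compare components of $\Vc_{k,n}$ by means of the second critical point.
Maps with marked critical points $c_1$, $c_2$ and a marked cycle $Z$ of period $n$ form an irreducible surface.
Let $D_i$ be the curve in this surface where $c_i$ falls into $Z$ after exactly $k$ steps.
Both $D_1$ and $D_2$ cover $\Vc_{k,n}$.
We call $D_1+D_2$ the \emph{linking divisor}.
The proof of Theorem A has three steps.
\begin{enumerate}
\item The linking divisor is connected.
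In a suitable compactification, the intersections of $D_1$ with $D_2$ outweigh the negative self-intersection of each component, and the Hodge index theorem applies.
\item Two components of the linking divisor that meet have Galois conjugate images in $\Mc_2$.
At a point of $D_1\cap D_2$, there is a place above $2$ where exchanging the critical points acts as a power of Frobenius.
\item Some component of $\Vc_{k,n}$ is defined over $\Q$.
\end{enumerate}

\subsubsection*{How the proof compares with known approaches}
The approach of \cite{BEK} restricts the equation of $\Vc_{k,n}$ to the line of polynomials and applies the Eisenstein criterion, following Goksel \cite{Gok}.
This requires the Gleason polynomial of period $n$ to be irreducible modulo $2$, which happens only for $n\le 3$.
Our Lemma \ref{l:eis} is a local form of the same argument.
Step (3) follows \cite{Bou,BEK} and, most closely, Ramadas \cite{Ram}.
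She used a rational point at infinity to deduce irreducibility of the periodic curves from that of the Gleason polynomials over $\Q$, and she reports a similar point for $k=2$.
Arfeux and Kiwi \cite{AK} proved irreducibility of the periodic curves of cubic polynomials.
Their escape regions have no counterpart in our setting.

Several other tools are borrowed.
The arguments with quadratic differentials in Section \ref{ss:qd} are of the kind developed in \cite{DH,E99,Lev}.
The product formula was applied to multipliers of post-critically finite maps in \cite{BIJL}.
The description of degenerate maps in Section \ref{ss:shape} is essentially contained in \cite{M93,E00,K14}, and Kiwi \cite{K25} studied the asymptotics of transversality on periodic curves.
We include proofs of the statements that we need.

\subsection*{Terminological conventions}
The critical values of $f$ are $v_i=f(c_i)$, and we set $a_j=f^j(c_1)$.
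The involution that exchanges points with the same image is denoted by $\iota$.
We use the following known results without proof.

\smallskip\noindent
(K1) \cite{M93}
The multipliers $\lambda_1$, $\lambda_2$, $\lambda_3$ of the fixed points satisfy
$$X:=\lambda_1\lambda_2\lambda_3=\lambda_1+\lambda_2+\lambda_3-2.$$
Their first two elementary symmetric functions identify $\Mc_2$ with $\C^2$.
Galois conjugation of subsets of $\Mc_2$ refers to these coordinates.

\smallskip\noindent
(K2) \cite{Bou,BT}
The curve of pairs $(c,z)$ such that $z$ has exact period $n$ under $z^2+c$ is irreducible.

\smallskip\noindent
(K3) \cite[Theorem 2.2]{McM}
A stable algebraic family of quadratic rational maps is constant in $\Mc_2$.
Thus, if $c_1$ has a finite orbit along an irreducible algebraic curve that is not constant in $\Mc_2$, then $c_2$ is active.
By Montel's theorem, $c_2$ has a finite orbit at some but not all points of the curve.
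In particular, post-critically finite quadratic maps are defined over $\ol\Q$ up to conjugacy.

\smallskip\noindent
(K4) \cite{M06}
The basin of a parabolic cycle contains a critical point with an infinite orbit.
If every critical orbit is finite or converges to a given parabolic fixed point, then all other cycles are superattracting or repelling.
In particular, this holds for all cycles of a post-critically finite map.

\smallskip\noindent
(K5) \cite[Theorem V.1.9]{Har}
By the Hodge index theorem, two disjoint divisors on a smooth projective surface cannot both have positive self-intersection.

\section{Normal forms and examples}
\subsection{Two normal forms}
Mark a fixed point of $f$ different from $c_1$, and let $\lambda$ be its multiplier.
There is a unique coordinate in which this fixed point is $\infty$, the point $c_1$ is $0$, and
\begin{equation}\label{e:N1}
f(w)=t+\frac{w^2}{1+\lambda w}.
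\end{equation}
In this coordinate,
\begin{equation}\label{e:diff1}
f(w)-f(w')=\frac{(w-w')(w+w'+\lambda ww')}{(1+\lambda w)(1+\lambda w')}.
\end{equation}
Suppose that $\lambda\ne 0$.
Then $c_2$ is the point $c=-2/\lambda$.
The substitution $w\mapsto c-w$ exchanges the critical points, preserves $\lambda$, and replaces $t$ with
\begin{equation}\label{e:swap}
t'=c+c^2-t.
\end{equation}
There is also a coordinate in which the marked fixed point is $\infty$, $c_1=1$ and $c_2=-1$.
In this coordinate, $\iota(z)=1/z$ and
\begin{equation}\label{e:N2}
f(z)=\mu\left(z+\frac 1z\right)+b,\qquad \mu=\frac 1\lambda,\qquad b^2=(2\mu-1)^2-\mu X,
\end{equation}
\begin{equation}\label{e:diff2}
f(z)-f(z')=\mu\,(z-z')\,\frac{zz'-1}{zz'}.
\end{equation}

\begin{lem}\label{l:escape}
Consider the map \eqref{e:N1} over a non-archimedean field, with $|\lambda|<1$.
If the orbit of $0$ is finite and avoids $\infty$, then $|t|\le 1$, and every finite orbit avoiding $\infty$ lies in the disk $|w|\le 1$.
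\end{lem}

\begin{proof}
For $|w|>1$, we have $|1+\lambda w|<|w|$, hence $|f(w)-t|>|w|$.
So $|f(w)|>|w|$ whenever $|w|>1$ and $|w|\ge|t|$.
The orbit of such a point is infinite or contains $\infty$.
Applying this to $w=t$ gives $|t|\le 1$, and the second claim follows.
\end{proof}

\subsection{The curve $\Vc_{2,2}$}
Put $c_1=0$, $c_2=\infty$ and $v_1=1$.
The orbit of $c_1$ must be $0\mapsto 1\mapsto u\mapsto -1\mapsto u$ for some $u$.
This determines the map:
$$
f(z)=\frac{u(u-2)z^2+u^2}{u^2-(u^2-2u+2)z^2}.
$$
Thus $\Vc_{2,2}$ is a rational curve.
The parameters $u=1\pm i$ give the two polynomials of type $(2,2)$, which are $z^2+i$ and $z^2-i$.
The map degenerates as $u\to 1$.
For general $k$ and $n$, we can still write down one degenerating branch.

\subsection{Rational branches at infinity}
\begin{lem}\label{l:rational}
Let $k\ge 2$ and $n\ge 2$.
Some irreducible component of $\Vc_{k,n}$ is defined over $\Q$.
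\end{lem}

\begin{proof}
Consider $f(z)=\eps(z+1)^2/z+\eta$, with $c_1=-1$ and $v_1=\eta$.
We will take for $\eps$, $\eta$ polynomials in $s$, $u$, $w$ vanishing at $s=0$.
We have $f(1/x)=f(x)=(\eps/x)\bigl((1+x)^2+\eta x/\eps\bigr)$.
By induction,
\begin{equation}\label{e:descent}
f^j(x)=\frac{\eps^j}{x}\,(1+O(s))\qquad\text{if $j\ge 1$ and $x/\eps^j$ is regular.}
\end{equation}

Suppose that $k\ge 3$.
Set $\eps=s^2$, $\eta=\eps^{k+n-3}u$ and $z_0=-1+s^{n-2}w$.
Then $z_1=f(z_0)=\eps^{n-1}(w^2/z_0+\eps^{k-2}u)$.
Impose the equations
$$f^{n-1}(z_1)/z_0=1,\qquad z_1\,f^{k-2}(\eta)=1.$$
At $s=0$ they become $w^{-2}=1$ and $w^2/(uz_0)=1$.
This system has the nondegenerate solution $w=-1$, $u=1/z_0$.

Suppose that $k=2$.
Set $\eta=s$, $\eps=s^2w$ and $x=\eps^{n-1}su$.
Impose the equations
$$f(s)/s=x/s,\qquad s\,f^{n-1}(x)=1.$$
At $s=0$ they become $w+1=0$ and $1/u=1$.

In both cases, the implicit function theorem gives convergent solutions $u,w\in\Q[[s]]$.
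The equations imply that $a_{k+n-1}=1/a_{k-1}$, so $a_{k+n}=a_k$.
By \eqref{e:descent}, the points $a_1,\dots,a_{k+n-1}$ have pairwise different orders in $s$.
Hence $c_1$ has type $(k,n)$.
The multiplier at $\infty$ is $1/\eps$, so we obtain a nonconstant branch of $\Vc_{k,n}$ whose coordinates lie in $\Q((s))$.
Vanishing of a polynomial on this branch is a system of linear conditions with rational coefficients.
Therefore, the component containing the branch is defined over $\Q$.
\end{proof}

\section{Proof of Theorem A}
\label{s:A}
The case $n=1$ is proved in \cite{BEK}.
Until the end of Section \ref{s:conn}, we fix $k\ge 2$ and $n\ge 2$.

\subsection{A surface with a marked cycle}
Consider the map \eqref{e:N2} over the field $\C(\mu,b)$.
Choose a cycle $Z$ of exact period $n$, and set
$$
Y=f^{-(k-1)}(Z),\qquad Y^-=f^{-(k-2)}(Z),\qquad Y^+=Y-Y^-.
$$
Each of the sets $Y^\pm$ has $2^{k-2}n$ elements.
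Adjoin to $\C(\mu,b)$ the fixed points of $f$ and the points of $Y$.
Let $S$ be the normalization of $\Mc_2$ in the resulting field.
It is an irreducible normal affine surface, finite over $\Mc_2$.

The functions $\lambda_j$ are regular on $S$, and by (K1) they have no common zero.
Where $\lambda_j\ne 0$, the normal form \eqref{e:N2} attached to the $j$-th fixed point has regular coefficients, since $S$ is normal.
These normal forms glue to a family $f$ of quadratic maps on a $\P^1$-bundle over $S$.
The points $c_i$, $v_i$ and $y\in Y$ are sections of this bundle.

Every triple $(f,c_1,Z)$, where $Z$ is a cycle of exact period $n$ with multiplier different from $1$, occurs in this family up to conjugacy.
Indeed, the space of pairs $(f,c_1)$ is irreducible.
The points of period $n$ form a covering of a Zariski open subset of this space.
By (K2), this covering is connected already over the polynomials.
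So the triples form an irreducible variety, and the claim follows from the finiteness of $S$ over $\Mc_2$.

At special points of $S$, the cycle $Z$ may collapse to a cycle of period $m<n$.
The multiplier $\Theta$ of the latter cycle then satisfies
\begin{equation}\label{e:collapse}
\Theta^{n/m}=1,\qquad \Theta\ne 1.
\end{equation}
Otherwise, $f^n(x)-x$ and $f^m(x)-x$ would vanish to the same order on it, and there would be no points of exact period $n$ nearby.

\subsection{Components of the linking divisor}
Two different sections $p$, $p'$ define an effective Cartier divisor $\{p=p'\}$ on $S$.
For $i=1,2$, set
$$
E_i=\sum_{y\in Y^+}\{v_i=y\}=\sum_{z\in Z}\{f^{k-1}(c_i)=\iota(z)\}.
$$
Suppose that $c_i=z$ at some point of the summand indexed by $z$.
Then $Z$ is superattracting there, so it has exact period $n$ by \eqref{e:collapse}, and $n$ divides $k-1$.
Conversely, let $n$ divide $k-1$.
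Near a point where $c_i=z$, take a fiber coordinate with $c_i=0$ and $\iota(x)=-x$.
Since $f^{k-1}(z)=z$, we have $f^{k-1}(c_i)-\iota(z)=2z+O(z^2)$.
Thus, near $\{c_i=z\}$, the summand coincides with the divisor $\{c_i=z\}$.

\begin{dfn}[Linking divisor]
Set $D_i=E_i-\sum_{z\in Z}\{c_i=z\}$ if $n$ divides $k-1$, and $D_i=E_i$ otherwise.
The \emph{linking divisor} is $D=D_1+D_2$.
\end{dfn}

This is an effective Cartier divisor.
At every point of $D_i$, we have $f^{k-1}(c_i)=\iota(z)$ for some $z\in Z$ different from $c_i$.

\begin{lem}\label{l:comp}
Every irreducible component $\Gamma$ of $D_1$ contains a post-critically finite map.
At the generic point of $\Gamma$, the point $c_1$ has type $(k,n)$, and $c_2$ has an infinite orbit.
The images of these curves $\Gamma$ in $\Mc_2$ are exactly the components of $\Vc_{k,n}$.
\end{lem}

\begin{proof}
The claims about $c_2$ follow from (K3).
At a post-critically finite point of $\Gamma$, the cycle $Z$ has exact period $n$, by (K4) and \eqref{e:collapse}.
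Hence it does so generically.
Generically, the point $z$ with $a_{k-1}=\iota(z)$ is not critical.
So $a_{k-1}$ is not periodic, and $c_1$ has type $(k,n)$.
Conversely, every component of $\Vc_{k,n}$ is a curve containing a post-critically finite map.
The marked cycle of its generic map is therefore not parabolic, and this map occurs in $D_1$.
\end{proof}

The same holds for $D_2$, with the critical points exchanged.
The \emph{label} of a component of $D$ is the Galois orbit of its image in $\Mc_2$.
Theorem A will be deduced from the following two results.

\begin{thm}\label{t:labels}
Components of $D$ that intersect have the same label.
If $n=2$, then all components of $D$ have the same label.
\end{thm}

\begin{thm}\label{t:conn}
If $n\ge 3$, then $D$ is connected.
\end{thm}

\begin{proof}[Proof of Theorem A using Theorems \ref{t:labels} and \ref{t:conn}]
All components of $D$ have the same label.
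By Lemma \ref{l:comp}, the Galois group of $\Q$ acts transitively on the components of $\Vc_{k,n}$.
By Lemma \ref{l:rational}, it fixes one of them.
\end{proof}

\section{Intersection points of the linking divisor}
In this section, we prove Theorem \ref{t:labels}.
We treat post-critically finite points by reduction modulo $2$, and all other points by quadratic differentials.

\subsection{Quadratic differentials}
\label{ss:qd}
Recall that the poles of a nonzero meromorphic quadratic differential on the sphere have total order at least $4$.

\begin{lem}\label{l:contr}
Let $g$ be a quadratic rational map, and let $Q\ne 0$ be a meromorphic quadratic differential with $g_*Q=Q$.
Suppose that sets $W_j$ of finite $|Q|$-mass increase to the complement of a finite set, and that the $|Q|$-mass of $g^{-1}(W_j)-W_j$ tends to $0$.
Then $g^*Q=2Q$.
\end{lem}

\begin{proof}
We have
$$
0\le\int_{W_j}\bigl(g_*|Q|-|g_*Q|\bigr)=\int_{g^{-1}(W_j)}|Q|-\int_{W_j}|Q|\le\int_{g^{-1}(W_j)-W_j}|Q|.
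$$
Hence $g_*|Q|=|g_*Q|$, and the two local summands of $g_*Q$ have the same argument.
So the meromorphic function $Q/g^*Q$ is real, hence constant.
The constant is $1/2$ because $g_*g^*Q=2Q$.
\end{proof}

The next lemma will be used in Section \ref{s:punct}.

\begin{lem}\label{l:tau}
Let $g(z)=z+1/z+T$ and $x_0=1$, or let $g(z)=z^2+T$ and $x_0=0$.
Suppose that the orbit $x_j=g^j(x_0)$ is finite and that $x_0$ is not periodic.
Then the sum
$$\tau(g)=\sum_{j\ge 1,\ x_j\ne\infty}\frac 1{(g^{j-1})'(x_1)}$$
converges and is different from $0$.
\end{lem}

\begin{proof}
By (K4), the orbit of $x_1$ contains no critical point, and it ends at $\infty$ or in a repelling cycle.
So the sum converges.
Set
$$Q=\sum_{j\ge 1,\ x_j\ne\infty}\frac{dz^2}{(g^{j-1})'(x_1)\,(z-x_j)}.$$
This differential has a pole at $x_1$, and its polar parts in $\C$ agree with those of $g_*Q$ away from the critical values.
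Suppose that $\tau(g)=0$.
Then $Q$ has at most a double pole at $\infty$.
In the first case, $g$ is tangent to the identity at $\infty$, so $Q-g_*Q$ has at most three poles, all simple.
In the second case, it has at most a simple pole at $x_1$ and a double pole at $\infty$.
Hence $g_*Q=Q$.

Lemma \ref{l:contr} applies with $W_j=\{|z|<j\}$, and gives $g^*Q=2Q$.
Compare the leading terms at $\infty$.
In the first case, those of $g^*Q$ and $Q$ are equal.
In the second case, they have the same order only if $Q$ has a double pole, and then their ratio is $4$.
Both cases are contradictory.
\end{proof}

\begin{prop}\label{p:smooth}
Consider a point of $D_1$ at which $f$ is not post-critically finite.
In the manifold of pairs $(f,c_1)$, all nearby pairs of type $(k,n)$ lie on one smooth hypersurface.
\end{prop}

\begin{proof}
The orbit of $c_2$ is infinite.
It follows that $c_1$ has type $(k,m)$ with $m$ dividing $n$, and that the orbit of $v_1$ contains no critical point.
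Choose a coordinate in which the orbit of $c_1$ lies in $\C$.
Let $\Theta$ be the multiplier of its cycle.
We deform $f$ by post-composing it with the flow of a holomorphic vector field $\nu$.
This does not move the critical points.

Suppose that $m=n$, and set $H=a_{k+n}-a_k$.
The derivative of $H$ along the deformation is $\sum_{j=1}^{k+n-1}\alpha_j\nu(a_j)$, where
$$
\alpha_j=(\Theta-1)(f^{k-j})'(a_j)\ \text{ for } j<k,\qquad \alpha_j=(f^{k+n-j})'(a_j)\ \text{ for } j\ge k.
$$
Set $Q=\sum\alpha_j\,dz^2/(z-a_j)$.

Suppose that $m<n$, so that \eqref{e:collapse} holds.
The cycle $z_0=a_k,z_1,\dots,z_{m-1}$ moves holomorphically with $f$.
Let $H$ be the value at $x=a_k$ of the holomorphic function $(f^n(x)-x)/(x-z_0)$.
At the given map, $(f^n)''(z_0)$ is a multiple of $1+\Theta+\dots+\Theta^{n/m-1}=0$.
Hence $dH=(n/m)\,d\Theta/\Theta$.
Since $\Theta\ne 1$, we can solve the cyclic system $\alpha_j-f'(z_j)\alpha_{j+1}=f''(z_j)/f'(z_j)$.
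Using $\dot z_{j+1}=f'(z_j)\dot z_j+\nu(z_{j+1})$, we get
$$
\frac{\dot\Theta}{\Theta}=\sum_j\left(\nu'(z_j)+\frac{f''(z_j)}{f'(z_j)}\,\dot z_j\right)=\sum_j\bigl(\nu'(z_j)+\alpha_j\nu(z_j)\bigr).
$$
Set $Q=\sum\bigl((z-z_j)^{-2}+\alpha_j(z-z_j)^{-1}\bigr)dz^2$.

In both cases, $H$ vanishes on nearby pairs of type $(k,n)$, and $Q\ne 0$.
Suppose that $dH=0$.
Then the residues of $Q\nu$ in $\C$ add up to $0$ for $\nu=1,z,z^2$, so $Q$ is holomorphic at $\infty$.
The coefficients $\alpha_j$ are such that the polar parts of $Q$ and $f_*Q$ agree away from the critical values.
Thus $Q-f_*Q$ has at most two simple poles, and $f_*Q=Q$.

Apply Lemma \ref{l:contr}.
If $m=n$, then $Q$ is integrable.
If $m<n$, then remove disks around the points $z_j$ with small radii $r_j$ satisfying $r_{j+1}=|f'(z_j)|r_j$.
This is possible since $|\Theta|=1$, and the mass to be estimated is $O(r_0)$.
We obtain $f^*Q=2Q$, that is,
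$$\ord_xQ+2=\deg_xf\cdot(\ord_{f(x)}Q+2)\quad\text{for all }x.$$
Some forward image of $c_2$ is neither a zero nor a pole of $Q$.
So $Q$ vanishes at all iterated preimages of $c_2$.
There are infinitely many of them, a contradiction.
\end{proof}

\subsection{Reduction modulo 2}
\begin{lem}\label{l:place}
Let $f$ be post-critically finite.
Mark a fixed point outside of both critical orbits, and write $f$ in the form \eqref{e:N1}.
Then $\lambda\ne 0$, and there is a place of $\ol\Q$ above $2$ at which $|\lambda|<1$, $|t|\le 1$ and $|c|\le 1$.
\end{lem}

\begin{proof}
The numbers $t$, $\lambda$ are algebraic by (K3), and $\lambda\ne 0$ since the fixed point is not critical.
All Galois conjugates of $f$ are post-critically finite.
By (K4), we have $|\lambda|>1$ at all archimedean places.
The product formula gives a finite place with $|\lambda|<1$.
By Lemma \ref{l:escape}, we have $|t|\le 1$ and $|c|\le 1$ there.
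Thus $|2|=|\lambda c|<1$.
\end{proof}

Call an irreducible nonconstant polynomial $P\in\Z[t,\lambda]$ \emph{admissible} if $0$ has type $(k,n)$ under \eqref{e:N1} at generic points of the curve $P=0$.

\begin{lem}\label{l:eis}
A maximal ideal $\mf\subset\Z[t,\lambda]$ that contains $2$ and $\lambda$ contains at most one admissible polynomial, up to sign.
\end{lem}

\begin{proof}
The localization $A$ of $\Z[t,\lambda]$ at $\mf$ is a regular local ring, and $a_j\in A$.
Modulo $(2,\lambda)$, we have $f(w)=w^2+t$ and
\begin{equation}\label{e:mod2}
a_j=t+t^2+t^4+\dots+t^{2^{j-1}}.
\end{equation}
Suppose that $\mf$ contains an admissible polynomial.
By \eqref{e:diff1}, every such polynomial divides
$$F=a_{k-1}+a_{k+n-1}+\lambda a_{k-1}a_{k+n-1}$$
in $A$.
Thus $a_{k+n-1}\equiv a_{k-1}$ modulo $\mf$.
As $f$ is injective on the residue field, $a_{j+n}\equiv a_j$ modulo $\mf$ for all $j\ge 0$.

Suppose that $a_{k-1}\notin\mf$.
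Formula \eqref{e:diff1} applied to $a_{k+n-2}$ and $a_{k-2}$ shows that $a_{k+n-1}-a_{k-1}\in\mf^2$.
Hence $F\equiv 2a_{k-1}+\lambda a_{k-1}^2$ modulo $\mf^2$.
So $F\notin\mf^2$, and $F$ is irreducible in $A$.

Suppose that $a_{k-1}\in\mf$.
Let $m$ be the period of $0$ modulo $\mf$; it divides both $k-1$ and $n$.
Since $0$ is critical, $a_{jm}\equiv a_m$ modulo $a_m^2$ for all $j\ge 1$.
Thus $F=a_m(2+ra_m)$ with $r\in A$.
The polynomial \eqref{e:mod2} is separable, so $2$, $\lambda$, $a_m$ form a regular system of parameters.
Therefore, $2+ra_m$ is irreducible in $A$.
No admissible polynomial divides $a_m$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:labels}]
Let components $\Gamma$, $\Gamma'$ of $D$ meet at a map $f$.
We may assume that $\Gamma\subset D_1$.
If $f$ is not post-critically finite, then $\Gamma'\subset D_1$ as well.
By Proposition \ref{p:smooth}, the two curves have the same image in $\Mc_2$.

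Let $f$ be post-critically finite.
It has three different fixed points, and the orbit of $c_1$ contains none of them.
Mark one that is not in the orbit of $c_2$, and take a place given by Lemma \ref{l:place}.
Let $\mf$ be the kernel of the map $\Z[t,\lambda]\to\ol\F_2$ given by evaluation at $f$ and reduction.
Near $f$, the normal form \eqref{e:N1} sends $\Gamma$ to a curve $P=0$ with $P$ admissible.
We have $P\in\mf$, and $P$ determines the label of $\Gamma$.
If $\Gamma'\subset D_1$, then we are done by Lemma \ref{l:eis}.

If $\Gamma'\subset D_2$, then we have to use the parameters $(t',\lambda)$ given by \eqref{e:swap}.
The orbits of $0$ and $c$ both reach $Z$.
The reduced map $w^2+\bar t$ is a permutation of a finite field containing $\bar t$ and $\bar c$.
Hence $\bar c=\bar a_j$ for some $j\ge 0$.
By \eqref{e:swap} and \eqref{e:mod2},
$$\bar t'=\bar c+\bar c^{\,2}+\bar t=\bar t^{\,2^j}.$$
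So $(t',\lambda)$ defines the same ideal $\mf$, and Lemma \ref{l:eis} applies again.

Finally, let $n=2$.
Take a post-critically finite map on any component of $D$, and define $\mf$ as above.
We have $\bar a_2=0$, so $\bar t\in\{0,1\}$.
If $\bar t=0$, then both points of $Z$ lie in the disk $|w|<1$.
This is impossible since $f$ strictly contracts this disk by \eqref{e:diff1}.
Thus $\mf=(2,\lambda,t+1)$ for all components.
\end{proof}

\section{Dynamics: a map at a puncture}
\label{s:punct}
Let $L$ be the completed field of Puiseux series in $s$ over $\C$, with $\log|s|=-1$.
We write $\bar z\in\C$ for the residue of $z$ when $|z|\le 1$, and $z\sim z'$ when $z=uz'$ with $|u-1|<1$.
A disk in $L$ is \emph{small} if it is contained in an open disk of radius $1$.

In this section, $f$ is a quadratic map over $\C((s))$ whose critical point $c_1$ has type $(k,n)$ and lands on a cycle $Z$.
We assume that the fixed points and the points of $Y=f^{-(k-1)}(Z)$ are defined over $\C((s))$, and that $|\lambda_j|>1$ for some $j$.
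Our goal is Proposition \ref{p:disk}, which gives a disk of parameters of known size in which the critical relation has only one solution.

\subsection{The shape of the map}
\label{ss:shape}
By (K1), some fixed point has a multiplier with $|\lambda|\le 1$.
Mark such a point.
The coordinates on $\Mc_2$ are polynomials in the parameters $t$, $\lambda$ of \eqref{e:N1}, so $|t|>1$.
Lemma \ref{l:escape} now gives $|\lambda|=1$.
We pass to the normal form \eqref{e:N2}.
The coordinates on $\Mc_2$ are polynomials in $\mu^{\pm1}$ and $b$, so
$$|\mu|=1,\qquad |b|>1,\qquad |X|=|b|^2.$$
Set $\omega=\bar\mu$ and $A(z)=\mu z+b$.
Let $B_0$ be the closed unit disk, and set $B_i=A^i(B_0)$.

\begin{lem}\label{l:shape}
The number $\omega$ is a primitive $q$-th root of unity with $q\ge 2$.
We have $B_q=B_0$, and the disks $B_0,\dots,B_{q-1}$ are at distance $|b|$ from each other.
If $|z|=1$, then $f^i(z)\in B_i$ for $1\le i\le q$, and $f^q(z)$ has residue $g(\bar z)$, where $g(z)=z+1/z+T$ and $T\ne 0$.
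The $g$-orbit of $1$ is finite, and that of $-1$ is infinite.
\end{lem}

\begin{proof}
We have $f(z)=A(z+1/z)$, and $|f(z)-A(z)|<1$ for $|z|>1$.
If the disks $B_i$ were all different, then $a_i\in B_i$ would be an infinite orbit.
Let $q\ge 1$ be minimal with $B_q=B_0$.
Since $A^i(0)=b(1+\mu+\dots+\mu^{i-1})$, we have $\omega^q=1$ and $\omega\ne 1$.
If $\omega$ has order $q'$, then $|1-\mu^{q'}|=|1-\mu^q|$, so $q'=q$.
This proves the claims about the disks and the formula for $g$, with $T$ the residue of $A^q(0)$.

If $|z|\le 1$ and $z$ has a finite $f$-orbit, then $\bar z$ has a finite $g$-orbit.
Indeed, the latter orbit either reaches $0$ and then $\infty$, or is the reduction of the $f^q$-orbit of $z$.
So the $g$-orbit of $1$ is finite, which excludes $T=0$.
As $g$ has a parabolic fixed point at $\infty$, the orbit of $-1$ is infinite by (K4).
\end{proof}

We call a point \emph{marked} if its orbit reaches $Z$.

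\begin{lem}\label{l:marked}
A marked point $y$ lies in one of the disks $B_i$, and
$$|y+1|\ge 1,\qquad |y-v_2|=\max(1,|y-v_1|).$$
Moreover, one of the following holds:
\begin{enumerate}
\item $|y|=|b|$ and $f'(y)\sim\mu$;
\item $|y|=|b|^{-1}$ and $|f'(y)|=|b|^2$;
\item $|y|=1$, $|f'(y)|=|y-1|$ and $|f(y)-v_1|=|y-1|^2$.
\end{enumerate}
\end{lem}

\begin{proof}
The complement of $\bigcup B_i$ is forward invariant.
Suppose that it contains $Z$.
The map $f$ has a fixed point $z_*$ with $|z_*|=|b|$.
Multiplying \eqref{e:diff2} along the cycle, we get $\mu^n\prod_{z\in Z}\bigl(1-1/(zz_*)\bigr)=1$.
Hence $|\mu^n-1|<|b|^{-1}$.
Then $q$ divides $n$ and $|\mu^q-1|<|b|^{-1}$, which contradicts $T\ne 0$.

So all marked points lie in $\bigcup B_i$.
Since $1/y$ is marked together with $y$, only the three listed values of $|y|$ are possible.
If $|y+1|<1$ or $|y-v_2|<1$, then $-1$ would have a finite $g$-orbit.
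The remaining claims follow from \eqref{e:diff2} and $|v_1-v_2|=1$.
\end{proof}

\begin{lem}\label{l:pull}
Let $y\ne 1$ be marked, and let $U$ be a small disk of radius $r$ containing $f(y)$ but not $v_1$.
Let $U'$ be the disk around $y$ of radius $r/|f'(y)|$, open or closed as $U$ is.
Then $U'$ is small, and $f:U'\to U$ is an analytic bijection.
For $z,z'\in U'$, we have $z\sim y$, $f'(z)\sim f'(y)$ and $f(z)-f(z')\sim f'(y)(z-z')$.
\end{lem}

\begin{proof}
By \eqref{e:diff2}, the last three relations hold on the open disk around $y$ of radius $\min(|y|,|y-1/y|)$.
In the three cases of Lemma \ref{l:marked}, this radius is $|b|$, $|b|^{-1}$ and $|y-1|$.
In each case, $U'$ is small and lies in this disk.
In the third case, we use that $v_1\notin U$.
\end{proof}

We call $U'$ the \emph{pullback} of $U$ at $y$.
A small disk can be pulled back along a marked orbit until it contains $v_1$.

\subsection{Derivatives along the critical orbit}
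Set $d_j=|(f^j)'(v_1)|$.
An index $p\ge 1$ is a \emph{return} if $|a_p-1|<1$.
By Lemma \ref{l:marked}, we have $d_p<d_{p-1}$ exactly when $p$ is a return.
A return is \emph{deep} if $d_p\le 1$.

\begin{lem}\label{l:deriv}
We have $d_j\ge 1$ for all $j$.
Suppose that deep returns exist, and let $p$ be the first one.
Then $f^p$ maps a small closed disk around $1$ to itself, with reduction $h(\zeta)=\zeta^2+\gamma$ in a suitable affine coordinate.
The point $0$ is strictly preperiodic under $h$.
For $m\ge 0$ and $0\le i<p$,
\begin{equation}\label{e:renorm}
|a_{mp+i}|=|a_i|,\qquad (f^{mp+i})'(v_1)\sim (h^m)'(\gamma)\cdot(f^i)'(v_1).
\end{equation}
\end{lem}

\begin{proof}
Let $p$ be a deep return such that $d_j\ge 1$ for all $j<p$, and $d_j>d_p$ for all returns $j<p$.
Set $\eps=|a_p-1|$, and let $U_p$ be the closed disk of radius $\eps$ around $1$.
Pull it back to disks $U_j\ni a_j$ for $j=p-1,\dots,1$.
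We claim that this is possible.
Otherwise, some $U_{j+1}$ with $1\le j<p$ is defined and contains $v_1$.
Then $a_{p-j}\in U_p$ and $d_{p-j-1}=d_{p-1}/d_j$.
So $p-j$ is a return with $d_{p-j}\le \eps d_{p-1}/d_j\le d_p$, a contradiction.

The radius of $U_1$ is $\eps^2/d_p\ge\eps^2$.
Hence $f(U_p)\subset U_1$ and $f^p(U_p)\subset U_p$.
By \eqref{e:diff2} and Lemma \ref{l:pull}, for $z,z'\in U_p$,
\begin{equation}\label{e:return}
f^p(z)-f^p(z')\sim\theta\,(z-z')(zz'-1),
\end{equation}
where $\theta=\mu\,(f^{p-1})'(v_1)$ and $|\theta|=d_p/\eps$.

If some $d_j$ is less than $1$, then apply this to the first such index $p$.
Induction using \eqref{e:return} gives $|a_{(m+1)p}-a_{mp}|=d_p^m\eps$ for all $m$.
This is impossible for a finite orbit.
Thus $d_j\ge 1$ for all $j$.

Now apply the same argument to the first deep return $p$, for which $d_p=1$.
In the coordinate $\zeta=\theta(z-1)$, the disk $U_p$ is the closed unit disk, and $f^p$ reduces to $\zeta^2+\gamma$ by \eqref{e:return}.
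We have $a_{mp+i}\in U_i$ for $1\le i\le p$.
So Lemma \ref{l:pull} gives
$$(f^{mp+i})'(v_1)\sim (f^i)'(v_1)\prod_{j=1}^m2\zeta(a_{jp}),\qquad 0\le i<p.$$
Since $d_{mp}\ge 1$, no $\zeta(a_{jp})$ with $j\ge 1$ has residue $0$.
The remaining claims follow.
\end{proof}

\begin{lem}\label{l:mult}
The multiplier $\Theta$ of $Z$ satisfies $|\Theta|\ge 1$, and the residue of $1/\Theta$ has complex modulus less than $1$.
\end{lem}

\begin{proof}
The first claim follows from $d_j\ge 1$, and we may assume that $|\Theta|=1$.
If a deep return exists, then $Z$ meets $U_p$.
So $\bar\Theta^{\,p}$ is a power of the multiplier of a finite cycle of $h$, and this cycle is repelling.

Let $z_0$ be a point of $Z$ closest to $1$, and set $\eps=|z_0-1|$.
If $\eps\ge 1$, then case (2) of Lemma \ref{l:marked} does not occur on $Z$, because $|\Theta|=1$.
So $\bar\Theta$ is a power of the multiplier of a cycle of $g$ in $\C-\{\pm1\}$, which is repelling by (K4).

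It remains to find a deep return when $\eps<1$.
Pull back the closed disk of radius $\eps$ around $z_0$ along the cycle $z_{-1},z_{-2},\dots$
If we can make $n-1$ steps, then we get the closed disk around $z_1$ of radius $\eps^2=|z_1-v_1|$.
So, for some $i\ge 0$, the pullback at $z_{-i}$ is defined and contains $v_1$.
Then $|a_{i+1}-1|\le\eps$, and the radius of this pullback is
$$\eps/d_i\ge|z_{-i}-v_1|=|z_{-i-1}-1|^2\ge\eps^2.$$
Hence $d_{i+1}\le\eps d_i\le 1$, and $i+1$ is a deep return.
\end{proof}

\subsection{The parameter disk}
We deform $f$ keeping $X$ fixed.
Set $\mu_\eta=\mu+\eta/b$, and define $b_\eta$ by \eqref{e:N2} and $b_0=b$.
The binomial series shows that $b_\eta-b\in\eta\,\C[[s,\eta]]$.
Let $f_\eta$ be the corresponding map.
Set
$$\rho=\min\bigl(1,\ \min\{|y-v_1|:\ y\in Y,\ y\ne v_1\}\bigr).$$
Choose $\varrho\in\C((s))$ with $|\varrho|=\rho$, and substitute $\eta=\varrho x$.
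We write $y_0$ for $v_1$ regarded as a point of $Y$.

\begin{prop}\label{p:disk}
The finite fixed points of $f$ and the points $y\in Y$ continue, for the family $f_\eta$, to elements of $\C[[s,x]][1/s]$.
For $|x|<1$, we have $v_2(\eta)\ne y(\eta)$ for all $y\in Y$, and $v_1(\eta)\ne y(\eta)$ for all $y\ne y_0$.
Finally,
$$v_1(\eta)-y_0(\eta)=\varrho\,x\cdot(\text{a unit of }\C[[s,x]]).$$
\end{prop}

\begin{proof}
The finite fixed points solve $(\mu_\eta-1)z^2+b_\eta z+\mu_\eta=0$.
They continue since $|b|>1$ and $\omega\ne 1$.

For $y\in Y$ and $j\ge 0$, let $U_j(y)$ be the pullback at $y$ of the open disk of radius $\rho$ around $f^j(y)$.
We show by induction on $j$ that it is defined, and that it contains $v_1$ only if $y=y_0$.
We have $f(y)\ne v_1$ since $c_1\notin Y$.
So $U_{j-1}(f(y))$ avoids $v_1$, and $U_j(y)$ is defined.
If $v_1\in U_j(y)$, then the radius of $U_j(y)$ is $\rho/d_j\le\rho$, and so $y=y_0$.

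Since $|\Theta|\ge 1$, there is a largest disk $U(y)$ among the $U_j(y)$.
It is small and open, its radius is at least $\rho$, and a branch of $f^{-1}$ maps $U(f(y))$ into $U(y)$.
The disk $U(y_0)$ has radius $\rho$.
It is disjoint from the other disks $U(y)$, because neither disk contains the center of the other.

We have $f_\eta=M_\eta\circ f$, where $M_\eta$ is an affine isometry with $|M_\eta(z)-z|\le|\eta|$ for $|z|\le|b|$.
For $|x|<1$, the map $M_\eta$ preserves all disks $U(y)$.
So a branch of $f_\eta^{-1}$ maps $U(f(y))$ into $U(y)$.
Rescale each $U(y)$ to the open unit disk, taking $y$ to $0$.
These branches become power series in $x$ and in the disk coordinate, with coefficients in $\C[[s]]$ and without constant terms.
Their composition along $Z$ has derivative $1/\Theta$ at the origin.
By Lemma \ref{l:mult}, the number $1-1/\Theta$ is a unit of $\C[[s]]$.
The formal implicit function theorem continues $Z$, and the inverse branches continue the rest of $Y$.
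We obtain $y(\eta)\in U(y)$ for $|x|<1$.
Since $v_1(\eta)\in U(y_0)$ and $|v_2(\eta)-v_2|<1\le|y-v_2|$, the two inequalities of the proposition follow.

We also obtain $v_1(\eta)-y_0(\eta)\in\varrho x\,\C[[s,x]]$.
It remains to show that the derivative $\tau$ of this difference in $\eta$ at $0$ satisfies $|\tau|=1$.
Write $\dot f(z)=(z+1/z)/b+\dot b$ for the derivative of $f_\eta(z)$ at $\eta=0$, and set
$$t_j=\dot f(a_j)/(f^j)'(v_1).$$
Differentiating the relations between the points $y(\eta)$ along the orbit of $y_0$ gives
$$\tau=\sum_{j=0}^{k-1}t_j+\frac 1{1-1/\Theta}\sum_{j=k}^{k+n-1}t_j.$$
We have $|t_j|\le 1/d_j\le 1$, and $t_{j+n}=t_j/\Theta$ for $j\ge k$.
By Lemma \ref{l:mult}, the residue $\bar\tau$ is the sum of the absolutely convergent complex series $\sum_{j\ge 0}\bar t_j$.

Only indices with $d_j=1$ contribute.
By Lemma \ref{l:marked}, they form blocks $j,\dots,j+q-1$, where $j$ runs through the set
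$$J=\{j\ge 0:\ |a_j|=1,\ d_j=1\}.$$
In such a block, $a_{j+i}\in B_i$.
So the block contributes the residue of $1/(f^j)'(v_1)$ multiplied by
$$\sum_{i=0}^{q-1}\omega^{-i}\left(\frac{1-\omega^i}{1-\omega}+\ol{\dot b}\right)=\frac q{\omega-1}.$$
Until the critical orbit first enters the disk $|z|<1$, the elements of $J$ are the multiples $mq$, and $(f^{mq})'(v_1)$ has residue $(g^m)'(g(1))$.
The point $1$ is not periodic under $g$, since $d_j\ge 1$.
After the orbit enters this disk, we have $d_j>1$ until the first deep return.
Hence, if there is no deep return, then $\bar\tau=q\,\tau(g)/(\omega-1)$.
If there is one, then $\bar\tau=q\,\tau(g)\tau(h)/(\omega-1)$ by \eqref{e:renorm}.
In both cases, $\bar\tau\ne 0$ by Lemma \ref{l:tau}.
\end{proof}

\section{Geometry: connectedness of the linking divisor}
\label{s:conn}
A \emph{puncture} of $D$ is a point at infinity of the normalization of a component of $D$.
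Since $S$ is finite over $\Mc_2$, some $\lambda_j$ has a pole at every puncture.
By Lemma \ref{l:comp}, Section \ref{s:punct} applies there, with the critical points exchanged in the case of $D_2$.
In particular, $X$ has a pole at every puncture.

Let $e$ be a common multiple of the orders of these poles.
Adjoin $s=X^{-1/e}$ to the function field of $S$.
This replaces $S$ with a finite cover and $D$ with its pullback.
It suffices to prove Theorem \ref{t:conn} for this cover, for which we keep the same notation.
Now $s$ is a local parameter at every puncture.

\subsection{A projective model}
Let $\xi$ be a puncture of a component $\Gamma$.
We use the normal form \eqref{e:N2} attached to the first fixed point whose multiplier has no pole at $\xi$.
The field $\C(S)$ is generated over $\C(s,\mu)$ by $b$, the fixed points and the points of $Y$.
At the generic point of $\Gamma$, these are simple roots of their defining equations.
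So $(s,\mu)$ are local coordinates there, and Proposition \ref{p:disk} describes the Taylor expansions of the generators.
We obtain an embedding of $\C(S)$ into the fraction field of $\C[[s,x]]$.
Regular functions on $S$ are integral over $\Mc_2$, so they go to $\C[[s,x]][1/s]$.
Thus the values $|x|<1$ parametrize a disk $\Delta_\xi$ of $L$-points of $S$.
On this disk, $\mu$ is a coordinate, and $D$ is the divisor $x=0$.

\begin{lem}\label{l:model}
There is a smooth projective model $\widetilde S$ of $S$ and an effective divisor $\widetilde D$ on it with the following properties.
\begin{enumerate}
\item If $\widetilde D$ is connected, then so is $D$.
\item Every connected component of $\widetilde D$ contains the strict transform of a component of $D$.
The other irreducible components $G$ of $\widetilde D$ satisfy $\widetilde D\cdot G=0$.
\item On the normalization of a strict transform, $\Oc(\widetilde D)$ is the extension of $\Oc(D)$ generated by $1/x$ at each puncture.
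\end{enumerate}
\end{lem}

\begin{proof}
Fix $\xi$, and let $N$ be the order of $\varrho/b$ in $s$.
Let $\mu^*\in\C[s]$ agree with the expansion of $\mu|_\Gamma$ modulo $s^{N+1}$.
Then $x'=(\mu-\mu^*)/s^N$ belongs to $\C(S)$, and $\C[[s,x']]=\C[[s,x]]$.
Let $S_\xi$ be the normalization of $\P^1\times\P^1$, with coordinates $(s,x')$, in $\C(S)$.
As $\C[[s,x]]$ is integrally closed, our embedding gives a formal section of $S_\xi$ over the origin.
Since $S_\xi$ is normal, it has a smooth point $o_\xi$ with completed local ring $\C[[s,x]]$.
The $L$-points specializing to $o_\xi$ form the disk $\Delta_\xi$.
Near $o_\xi$, the closure of $D$ is the smooth curve $x=0$.

Different disks $\Delta_\xi$ are disjoint.
Indeed, exactly one $\lambda_j$ has absolute value greater than $1$ on $\Delta_\xi$, the same one throughout the disk.
So two intersecting disks use the same coordinate $\mu$.
Their images in the $\mu$-line are nested, and by the identity principle so are the disks themselves.
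But each disk contains only one point of $D$.

Let $\widetilde S$ be a smooth projective surface with birational morphisms to a projective closure of $S$ and to all $S_\xi$.
Let $F_\xi\subset\widetilde S$ be the preimage of $o_\xi$.
These sets are disjoint, since a generic arc through a common point would give a common point of two disks.
Define $\widetilde D$ as the pullback of $D$ over $S$, and as the pullback of $\{x=0\}$ near each $F_\xi$.
Each $F_\xi$ meets only one strict transform, which gives (1).
Each component $G$ as in (2) is contracted to a point of $S$ or to some $o_\xi$, and $\widetilde D$ is a pullback near $G$.
This gives (2), and (3) holds by construction.
\end{proof}

\subsection{Degrees on a component}
From now on, $\Gamma$ is the normalization of a component of $D_1$.
On $\Gamma$, the sections $y\in Y$ are different, and $v_1=y_0$ for exactly one $y_0\in Y^+$.
Sums over $\xi$ run through the punctures of $\Gamma$.
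Absolute values at $\xi$ refer to the coordinate $z$ of the normal form chosen there.

We consider the sections $c_i$, $v_i$ and $y\in Y$.
For two different sections, let $p\cdot p'\ge 0$ be the degree of the divisor $\{p=p'\}$ on the affine curve $\Gamma$.
Let $T_p$ be the tangent line to the fiber at $p$.
Extend this line bundle over the punctures using the generator $\partial/\partial z$.
Set
$$
\kappa(p)=\tfrac12\deg T_p,\qquad \ell(p)=\sum_\xi\log|p|,\qquad \Lambda=\sum_\xi\log|b|>0.
$$

\begin{lem}\label{l:deg}
The following relations hold, where $y\in Y$.
\begin{enumerate}
\item $p\cdot p'=\kappa(p)+\kappa(p')+\sum_\xi\log|p-p'|$.
\item $\kappa(c_2)=-\kappa(c_1)=\frac13\Lambda$ and $\kappa(v_2)=-\kappa(v_1)=\frac23\Lambda$.
\item $\kappa(f(y))=2\kappa(y)+\ell(y)$ and $\kappa(y)\le\Lambda$.
\item $\sum_{y\in Y^-}\kappa(y)=\sum_{z\in Z}\kappa(z)=-\sum_{z\in Z}\ell(z)$.
\end{enumerate}
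\end{lem}

\begin{proof}
The expression $(p-p')^2\,\partial/\partial z\otimes\partial/\partial z$ is M\"obius invariant, so it is a section of $T_p\otimes T_{p'}$.
Counting its zeros and poles gives (1).

Applying (1) to $c_1$, $c_2$, we get $\kappa(c_1)+\kappa(c_2)=0$.
The second derivative of $f$ identifies $T_{c_i}^{\otimes 2}$ with $T_{v_i}$, also at the punctures.
So $\kappa(v_i)=2\kappa(c_i)$.
By \eqref{e:collapse}, the point $c_1$ is nowhere fixed on $\Gamma$.
Hence $0=c_1\cdot v_1=3\kappa(c_1)+\Lambda$, which proves (2).

The derivative $T_y\to T_{f(y)}$ vanishes where $y$ is critical.
At a puncture, its absolute value is $|y-1||y+1|/|y|^2$.
By (1), we get $2\kappa(f(y))-2\kappa(y)=2\kappa(y)+2\ell(y)$.
Since $\ell(y)\ge-\Lambda$ and $f(Y)\subset Y$, the maximum of $\kappa$ on $Y$ is at most $\Lambda$.
This proves (3).

Finally, $\ell(\iota(y))=-\ell(y)$, so $\kappa(y)+\kappa(\iota(y))=\kappa(f(y))$ by (3).
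This gives the first equality in (4).
Summing (3) over $Z$ gives the second.
\end{proof}

\begin{prop}\label{p:pos}
If $n\ge 3$, then the degree $I$ of $\Oc(\widetilde D)$ on the completion of $\Gamma$ is positive.
\end{prop}

\begin{proof}
The restriction of $\Oc(\{v_1=y_0\})$ to $\Gamma$ is $T_{v_1}$.
By Proposition \ref{p:disk}, the generator $1/x$ at a puncture corresponds to $\varrho\,\partial/\partial z$, up to a unit.
Also, $v_2\cdot y_0=0$.
Therefore,
\begin{equation}\label{e:I}
I=2\kappa(v_1)+\sum_\xi\log\rho+\sum_{y\in Y^+-\{y_0\}}(v_1\cdot y+v_2\cdot y)-\mathcal E,
\end{equation}
where $\mathcal E$ accounts for the divisors subtracted in the definition of $D$.
If $n$ does not divide $k-1$, then $\mathcal E=0$.
Otherwise, $c_1\notin Z$ at all points of $D_1$.
In this case, Lemmas \ref{l:marked} and \ref{l:deg} give
$$
\mathcal E=\sum_{z\in Z}c_2\cdot z=\tfrac13 n\Lambda+\sum_{z\in Z}\sum_\xi\log\frac{|z+1|}{|z|}\le\tfrac43n\Lambda.
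$$

For $y\in Y-\{y_0\}$, set $\delta(y)=\sum_\xi\max(0,-\log|v_1-y|)$.
By the definition of $\rho$, we have $\sum_\xi\log\rho\ge-\sum_y\delta(y)$.
By Lemmas \ref{l:marked} and \ref{l:deg},
\begin{equation}\label{e:delta}
\delta(y)=\sum_\xi\log\frac{|v_2-y|}{|v_1-y|}=v_2\cdot y-v_1\cdot y-\tfrac43\Lambda.
\end{equation}
Thus each $y\in Y^+-\{y_0\}$ satisfies $v_1\cdot y+v_2\cdot y-\delta(y)\ge\frac43\Lambda$.
Since $2\kappa(v_1)=-\frac43\Lambda$, formula \eqref{e:I} gives
\begin{equation}\label{e:main}
I\ge\tfrac43\,(2^{k-2}n-2)\,\Lambda-\sum_{y\in Y^-}\delta(y)-\mathcal E.
\end{equation}
For $y\in Y^-$, we use \eqref{e:delta} again:
\begin{equation}\label{e:cost}
\delta(y)\le\kappa(y)-\tfrac23\Lambda+\sum_\xi\log|v_2-y|\le\kappa(y)+\tfrac13\Lambda\le\tfrac43\Lambda.
\end{equation}
If $\delta(y)>0$, then $|v_2-y|=1$ at some puncture, and the middle inequality is strict.
So $\delta(y)<\frac43\Lambda$ in all cases.

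Let $k=2$.
Then $Y^-=Z$ and $\mathcal E=0$.
The cycle contains the two points $\iota(v_1)$ and $f(v_1)$.
At every puncture, they lie in $B_0$ and $B_2$, respectively, while $v_1\in B_1$.
So $\delta$ vanishes on them.
The other $n-2\ge 1$ points contribute less than $\frac43(n-2)\Lambda$, and $I>0$ by \eqref{e:main}.

Let $k\ge 3$.
By \eqref{e:cost} and Lemma \ref{l:deg}, the sum in \eqref{e:main} is at most $n\Lambda+\frac13\,2^{k-2}n\Lambda$.
Hence
$$I\ge\left((2^{k-2}-1)\,n-\tfrac83\right)\Lambda-\mathcal E.$$
If $k=3$, then $\mathcal E=0$ and $I\ge(n-\frac83)\Lambda>0$.
If $k\ge 4$, then $I\ge(\frac53n-\frac83)\Lambda>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:conn}]
By symmetry, Proposition \ref{p:pos} also holds for the components of $D_2$.
Let $D'$ be a connected component of $\widetilde D$, taken with its multiplicities.
Then $D'\cdot D'=\widetilde D\cdot D'>0$, by Lemma \ref{l:model} and Proposition \ref{p:pos}.
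By (K5), there is only one such component.
Hence $D$ is connected.
\end{proof}

This completes the proof of Theorem A.

\section{Captures}
\subsection{Proof of Theorem B}
We adapt the argument of Rees \cite[Section 1.8]{Rees}.
By (K3), a generic map in $\Vc_{k,n}$ has only one critical point with a finite orbit.
So Theorem A implies that the variety of pairs $(f,c_1)$ of type $(k,n)$ is irreducible.

Let the second critical value of $R$ have type $(l,m)$.
By assumption, $m\ge 2$.
Join $p$ to $R$ by a smooth path $f_t$, $t\in[0,1]$, in this variety.
We can arrange that, for $0<t<1$, the map $f_t^m$ has no multiple fixed points, and the critical value $v_2(t)$ has no type $(l',m')$ with $l',m'\le k+l+m+n$.
Indeed, these conditions exclude a proper subvariety, by (K3) and (K4).

Let $P_1$ be the union of the $R$-orbits of $c_1$ and $v_2$.
It does not contain $c_2$.
We continue $P_1$ to sets $P_t$ of distinct points with the same dynamics under $f_t$.
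The orbit of $c_1$ continues by the choice of the path.
A second cycle, if there is one, continues since the fixed points of $f_t^m$ are simple for all $t\in[0,1]$.
The remaining points are added one at a time, as preimages of points already constructed.
This is possible, and keeps the points distinct, provided that the image $x(t)$ of the new point is never a critical value.
Now $x(t)\ne v_1(t)$, because $c_1$ has already been included and the earlier points are distinct.
For $0<t<1$, we have $x(t)\ne v_2(t)$ by the choice of the path.
The same holds for $t=0$ since $m\ge 2$, and for $t=1$ since $c_2\notin P_1$.

Choose an isotopy $\theta_t$ of the sphere that starts at the identity and carries $P_0$ to $P_t$.
The path $\beta(t)=\theta_t^{-1}(v_2(t))$ starts at $\infty$, avoids $P_0$ for $t<1$, and ends in $P_0-p(P_0)$.
Let $\sigma_t$ be an isotopy that starts at the identity, fixes $p(P_0)$ pointwise, and satisfies $\sigma_t(\infty)=\beta(t)$.
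The branched coverings
$$g_t=\sigma_t^{-1}\circ\theta_t^{-1}\circ f_t\circ\theta_t$$
have the same critical values as $g_0=p$, and they coincide with $p$ on $P_0$.
By homotopy lifting, there is an isotopy $\chi_t$ starting at the identity such that $g_t\circ\chi_t=p$.
It fixes $P_0$ pointwise by continuity.
At $t=1$, we obtain
$$R\circ(\theta_1\circ\chi_1)=\theta_1\circ(\sigma_\beta\circ p).$$
The set $P_0$ contains the post-critical set of $\sigma_\beta\circ p$, and the homeomorphisms $\theta_1\circ\chi_1$ and $\theta_1$ are isotopic relative to $P_0$.
This is a Thurston equivalence.
\qed

\subsection{Some open questions}
The proofs leave the following questions unanswered.
\begin{itemize}
\item The path in Theorem B is not explicit.
Can it be computed from invariant spanning trees of $p$ and $R$, when such trees exist?
\item Is the monodromy group of $X:\Vc_{k,n}\to\C$ the full symmetric group?
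\item What are the components of the preperiodic curves of bicritical maps whose degree is not a prime power?
In these degrees, the map $z^d$ does not reduce to a power of Frobenius at any prime.
\end{itemize}

\end{document}
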